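\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.15in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\sA}{\mathcal{A}}
\newcommand{\sB}{\mathcal{B}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sQ}{\mathcal{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathbf{i}}
\newcommand{\eps}{\epsilon}
\newcommand{\vph}{\varphi}
\newcommand{\E}{\mathbb{E}_{\rm WP}^g}
\newcommand{\Eh}{\mathbb{E}_{\rm WP}^h}
\newcommand{\Prob}{\mathrm{Prob}_{\rm WP}^g}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Er}{Er}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\PSL}{PSL}

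\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newtheorem*{def*}{Definition}

\begin{document}

\title[Square-root error in PGT for large genus]{Square-root error in the prime geodesic theorem for large genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix $\eps>0$ and a function $\omega(g)$ tending to infinity arbitrarily slowly. We prove that a Weil--Petersson random closed hyperbolic surface of genus $g$ has, with probability tending to one, an error term at most $\omega(g)\,t^{\frac12+\eps}$ in the Prime Geodesic Theorem, for all $t\geq2$ at once. This proves a conjecture of Wu and Xue in a stronger form. The exponent $\frac12$ cannot be lowered, and $\omega$ cannot be taken bounded.

The main new ingredient is an essentially sharp bound for the number of pairs of closed geodesics whose length functions have nearly the same differential on Teichm\"uller space.
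\end{abstract}

\maketitle

\section{Introduction}

For a closed hyperbolic surface $X$ of genus $g\geq2$, write $0=\lambda_0<\lambda_1\leq\cdots$ for its Laplace eigenvalues and $\sP$ for the set of its oriented primitive closed geodesics. Let $\pi_X(t)$ count the $\gamma\in\sP$ of length $\ell_\gamma\leq\ln t$. Selberg's trace formula yields the Prime Geodesic Theorem (PGT)
\[
\pi_X(t)=\Li(t)+\sum_{\frac34<s_j<1}\Li(t^{s_j})+O_X\Big(\frac{t^{3/4}}{\ln t}\Big),
\]
where $\Li(t)=\int_2^t\frac{dx}{\ln x}$ and $\lambda_j=s_j(1-s_j)$; see \cite[Chapter 9]{Buser}. By analogy with the Riemann hypothesis, one expects that $\frac34$ may be lowered to $\frac12+\eps$. Progress has come from arithmetic. For the modular surface, work of Iwaniec \cite{Iwa84}, Luo--Sarnak \cite{LS95} and Cai \cite{Cai02} led to the exponent $\frac{25}{36}+\eps$ of Soundararajan--Young \cite{SY13}. Acosta Reche \cite{AR26} recently reached $0.6936$ for congruence groups, and notes that a newly announced zero-free region for Dirichlet $L$-functions would give $\frac{29}{42}+\eps$.

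Let $\Prob$ and $\E$ denote probability and expectation for the Weil--Petersson measure on the moduli space $\M_g$. Wu and Xue \cite[Theorem 1]{WX} proved that for any $t=t(g)>2$,
\begin{equation}\label{e-WX}
|\pi_X(t)-\Li(t)|\leq c\cdot g\cdot t^{\frac34+\eps}
\end{equation}
with probability tending to one, and they conjectured the same bound with $\frac12$ in place of $\frac34$. Small eigenvalues are no longer an obstacle, since Anantharaman--Monk \cite{AM25} proved that typically $\lambda_1>\frac14-o(1)$, and Hide--Macera--Thomas \cite{HMT} gave a polynomial rate. But the exponent $\frac34$ also arises from the large eigenvalues, which these results do not control. When $g\to\infty$ first and $t\to\infty$ afterwards, square-root fluctuations are known by Mirzakhani--Petri \cite{MP19}, Rudnick \cite{Rud26} and Leung \cite{Leu26}.

We prove the conjecture of Wu and Xue. We also remove the factor $g$, and the exceptional set does not depend on $t$.

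\begin{theorem}\label{mt-1}
For every $\eps>0$ and every function $\omega(g)\to\infty$,
\[
\lim_{g\to\infty}\Prob\Big(X\in\M_g;\ |\pi_X(t)-\Li(t)|\leq\omega(g)\,t^{\frac12+\eps}\ \text{ for all }t\geq2\Big)=1 .
\]
\end{theorem}

In particular, for each $\eps>0$ there are closed hyperbolic surfaces with $\pi_X(t)=\Li(t)+O(t^{\frac12+\eps})$ as $t\to\infty$. We know of no earlier example of finite area with an exponent below $\frac23$.

\begin{rem*}
By \cite{MP19}, for fixed $t$ the variable $\frac12\pi_X(t)$ converges in law to a Poisson variable, whose mean is $\sim\frac12\Li(t)$ for large $t$. So Theorem \ref{mt-1} fails for bounded $\omega$, and it fails for any exponent below $\frac12$. The genus has to be large in terms of $\eps$: we do not prove that one surface works for all $\eps$.
\end{rem*}

Fix $\eta\in C_c^\infty(-1,1)$ with $\eta\geq0$ and $\sum_{n\in\Z}\eta(x-n)=1$, and set
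\[
S_L(T)=\sum_{\gamma\in\sP}\eta(\ell_\gamma-L)\,e^{\ii T\ell_\gamma}.
\]
For large $T$, the trace formula loses a factor $T$ against square-root cancellation in this sum. This loss is the source of the exponent $\frac34$. We show that it disappears on average.

\begin{theorem}\label{mt-high}
Let $\eps,s\in(0,\frac1{100})$. There are sets $\sA_g\subset\M_g$ with $\liminf\Prob(\sA_g)\geq1-Cs$, where $C$ is universal, such that for large $g$, all $L\geq\frac1{11}\ln g$ and all $T\geq e^{\eps L}$,
\[
\E\big[\mathbf 1_{\sA_g}|S_L(T)|^2\big]\leq2e^{(1+2\eps)L}.
\]
\end{theorem}

After integration by parts on $\M_g$, a pair $(\gamma,\gamma')$ contributes to this second moment only where $d\ell_\gamma$ and $d\ell_{\gamma'}$ almost agree. Let $\Theta_\gamma$ be the holomorphic quadratic differential which represents $d\ell_\gamma$, and let $\sN(X,L)$ be the number of pairs $(\gamma,\gamma')\in\sP^2$ with
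\begin{equation}\label{e-pair}
|\ell_\gamma-L|\leq1,\qquad|\ell_{\gamma'}-L|\leq1,\qquad\|\Theta_\gamma-\Theta_{\gamma'}\|_\infty\leq e^{-\eps L/4}.
\end{equation}
The diagonal alone gives about $e^L/L$ pairs. The next result is deterministic. It holds for the \emph{regular} surfaces defined in Section \ref{s-pre}, which include those in $\sA_g$.

\begin{theorem}\label{mt-count}
Let $\eps,s\in(0,\frac1{100})$. For large $g$, every regular $X\in\M_g$ satisfies $\sN(X,L)\leq e^{(1+2\eps)L}$ for all $L\geq\frac1{11}\ln g$.
\end{theorem}

The proof has two cases. When $L=O(\ln g)$, we show that such a pair must cover its own trace twice. For larger $L$, we cut geodesics into boundedly many blocks and bound $\sN(X,L)$ by a moment of the trace of a random transfer matrix. We then estimate the norm of that matrix scale by scale.

Several ideas are borrowed. Theorem \ref{mt-high} is an upper-bound form of Berry's diagonal approximation \cite{Ber85}; see Gossart \cite{Gos19} and Moy \cite{Moy26} for rigorous versions based on random perturbations. The interpolation in the genus in Section \ref{s-low} is a fixed-order case of the polynomial method of \cite{CGTV,MPvH}, which was brought to $\M_g$ in \cite{HMT}. The encoding in Section \ref{s-short} is modelled on the counting of tangle-free paths in graphs \cite{Bor20}; for tangle-free surfaces see \cite{MT22}. Section \ref{s-long} uses the Fourier approach to small ball probabilities \cite{Hal77} and a form of Wolff's two-ends reduction \cite{Wol95}.

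\subsection*{Notations}
The parameters $\eps,s\in(0,\frac1{100})$ are fixed from now on. We write $f_1\prec f_2$ or $f_1=O(f_2)$ if $|f_1|\leq Cf_2$, and $f_1\asymp f_2$ if $f_1\prec f_2\prec f_1$. The genus $g$ is assumed large. Implied constants and the meaning of ``large'' may depend on $\eps,s,\eta$ and on the parameters called fixed in a statement. They never depend on $g,X,L,T$ or $N$.

\subsection*{Plan of the paper}
Section \ref{s-pre} collects the results that we quote. In Section \ref{s-red} we derive Theorem \ref{mt-1} from Theorem \ref{mt-high} and a bound for small $T$, which is proved in Section \ref{s-low}. In Section \ref{s-high} we derive Theorem \ref{mt-high} from Theorem \ref{mt-count}. The two cases of Theorem \ref{mt-count} occupy Sections \ref{s-short} and \ref{s-long}.

\section{Preliminaries}\label{s-pre}

We write $X=\Gamma\backslash\HH$, where $\HH$ is the upper half-plane with distance $d$.

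\subsection*{Closed geodesics and the trace formula}
At most $6g-6$ elements of $\sP$ have length $\leq1$, and
\begin{equation}\label{e-buser}
\pi_X(e^l)\leq ge^{l+7}\qquad(l>0);
\end{equation}
see \cite[Theorem 4.1.6 and Lemma 6.6.4]{Buser}. Write $\lambda_j=\frac14+r_j^2$ and $\widehat\vph(r)=\int\vph(x)e^{-\ii rx}dx$. For even $\vph\in C_c^\infty(\R)$, Selberg's trace formula \cite[Theorem 9.5.3]{Buser} reads
\begin{equation}\label{e-trace}
\sG(\vph):=\sum_{\gamma\in\sP}\sum_{k\geq1}\frac{\ell_\gamma\,\vph(k\ell_\gamma)}{2\sinh(k\ell_\gamma/2)}
=\sum_{j\geq0}\widehat\vph(r_j)-(g-1)\int_\R r\tanh(\pi r)\widehat\vph(r)\,dr .
\end{equation}
Put $\sigma(X)=1+\ln^+(1/\sys(X))$. Take $\vph_0$ supported in $[-1,1]$ with $\widehat\vph_0\geq0$ on $\R$ and $\widehat\vph_0\geq1$ on $[-1,1]\cup\ii\R$. Applying \eqref{e-trace} to $r\vph_0(rx)$ gives $\#\{j;\,|r_j|\leq r\}\prec g\sigma(X)r^2$ for $r\geq1$. So in every genus
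\begin{equation}\label{e-weyl}
\sum_j(1+|r_j|)^{-4}\prec g\,\sigma(X).
\end{equation}

\subsection*{Weil--Petersson volumes and random surfaces}
Let $V_{g,n}(x)$ be the volume of the moduli space with boundary lengths $x$, and put $|x|=\sum x_i$, $V_{g,n}=V_{g,n}(0)$ and $V_g=V_{g,0}$. For fixed $n$ and $J$,
\begin{align}
1-O\Big(\frac{|x|^2}g\Big)&\leq\frac{V_{g,n}(x)}{V_{g,n}}\prod_i\frac{x_i/2}{\sinh(x_i/2)}\leq1,\label{e-vol1}\\
V_{g,n}&=C_0\frac{(2g-3+n)!\,(4\pi^2)^{2g-3+n}}{\sqrt g}\Big(1+\sum_{0<j<J}\frac{c_{n,j}}{g^j}+O(g^{-J})\Big),\label{e-vol2}\\
\frac{V_{g,n}(x)}{V_{g,n}}&=\sum_{0\leq j<J}\frac{f_{n,j}(x)}{g^j}+O\big((1+|x|)^{3J}e^{|x|/2}g^{-J}\big),\label{e-vol3}
\end{align}
where $C_0>0$, $c_{n,j}$ and $f_{n,j}$ do not depend on $g$. These are from \cite{MP19,NWX}, \cite{MZ15} and \cite[Corollary 1.4]{AM22} respectively.

\begin{theorem}\label{t-known}
Fix $A,\beta>0$ and $m\geq1$.
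\begin{enumerate}
\item \cite{Mirz13} $\E[1/\sys(X)]$ is bounded by a universal constant.
\item \cite{Mirz13,NWX} With probability tending to one, all $\gamma\in\sP$ of length $\leq\frac12\ln g$ are simple and non-separating.
\item \cite{AM25,HMT} With probability tending to one, $\lambda_1\geq\frac14-\eps^2$.
\item \cite[Section 7]{WX} Let $\ln\ln g\leq l\leq A\ln g$. Then $\E[\pi_X(e^l)]\prec e^{(1+\beta)l}$. The expected number of pairs of distinct simple non-separating closed geodesics of length $\leq l$ which intersect, or whose union separates, is $\prec e^{(2+\beta)l}/g$.
\item \cite[Section 7]{WX22}, \cite[Section 7.3]{WX} Let $l\leq A\ln g$. A non-simple closed geodesic, or an intersecting pair, of total length $\leq l$ fills a connected subsurface with area $\leq4l$ and geodesic boundary of length $\leq2l$. The expected number of such subsurfaces with area $\geq2\pi m$ is $\prec le^{4l}g^{-m}$.
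\end{enumerate}
\end{theorem}

\subsection*{Regular surfaces}
Put $R=\frac1{16}\ln g$.

\begin{def*}
We call $X\in\M_g$ \emph{regular} if
\begin{itemize}
\item[(R1)] $\sys(X)\geq s$;
\item[(R2)] every $\gamma\in\sP$ of length $\leq4R$ is simple;
\item[(R3)] $\pi_X(e^l)\leq(\ln g)^4e^{(1+\eps)l}$ for all $l>0$.
\end{itemize}
\end{def*}

By \eqref{e-buser}, condition (R3) is automatic for $l\geq\eps^{-1}\ln g$. Let $\sA_g$ be the set of $X$ such that $\sys(X)\geq2s$, every $\gamma\in\sP$ of length $\leq8R$ is simple, and
\[
\sum_{\gamma\in\sP,\ \ell_\gamma\leq2\eps^{-1}\ln g}e^{-(1+\eps)\ell_\gamma}\leq(\ln g)^3 .
\]
These surfaces are regular. By Theorem \ref{t-known}(4) with $\beta=\eps/2$, the last sum has expectation $\prec(\ln g)^2$. Together with parts (1) and (2), this gives $\liminf\Prob(\sA_g)\geq1-Cs$.

\begin{lemma}\label{l-tangle}
If $X$ is regular and $z\in\HH$, then $\#\{a\in\Gamma;\ d(z,az)\leq R\}\prec R$.
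\end{lemma}

\begin{proof}
Suppose that two such elements $a,b$ do not commute. They generate a free group whose convex core is a pair of pants or a one-holed torus. On these surfaces, the homology class of a simple closed curve is zero or indivisible. The element $a^2b^2$ is not a proper power in $\langle a,b\rangle$ and has class $(2,2)$, so its axis crosses one of its translates. Its length is at most $4R$, which contradicts (R2). Hence the elements lie in one cyclic group, and (R1) gives the bound.
\end{proof}

\subsection*{Quadratic differentials}
Let $\sQ$ be the space of holomorphic quadratic differentials on $X$. We define $L^p$ norms by means of the pointwise norm $(\im w)^2|q(w)|$ and hyperbolic area. We view $\sQ$ as a real Hilbert space with norm $\|\cdot\|=\|\cdot\|_2$. A holomorphic $\phi$ on $\HH$ with $\|\phi\|_1=\int_\HH|\phi|<\infty$ has a Poincar\'e series $\Theta\phi=\sum_{a\in\Gamma}a_*(\phi\,dw^2)\in\sQ$. Under (R1), the mean value inequality gives
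\begin{equation}\label{e-norms}
\|q\|_\infty\prec\|q\|,\qquad\|\Theta\phi\|\prec\|\phi\|_1 .
\end{equation}
Set $k_x(w)=\frac1{w-x}$, $k_\infty=0$, and
\[
\nu_{x,x'}=(k_x-k_{x'})\,dw,\qquad
\psi_\zeta=k_\zeta-(1-\zeta)k_0-\zeta k_1=\frac{\zeta(\zeta-1)}{w(w-1)(w-\zeta)} .
\]
Then $a_*\nu_{x,x'}=\nu_{ax,ax'}$ for $a\in\PSL_2(\R)$. For $\gamma\in\sP$, let $\Theta_\gamma$ be the sum of $\nu_{x,x'}^2$ over the lifts of $\gamma$, where $x,x'$ are the endpoints of the lift. The pointwise norm of $\nu_{x,x'}^2$ is $\cosh^{-2}$ of the distance to that lift.

Write $[x,x';y,y']=\big|\frac{(x-y)(x'-y')}{(x-y')(x'-y)}\big|$ for boundary points. Along a Beltrami differential $\mu$, the variational formulas of Gardiner and Ahlfors--Bers (see \cite{IT92}) give
\begin{equation}\label{e-var}
d\ell_\gamma(\mu)=\frac2\pi\re\int_X\mu\,\Theta_\gamma,\qquad
d\ln[x,x';y,y'](\mu)=-\frac2\pi\re\int_\HH\mu\,\nu_{x,x'}\nu_{y,y'} .
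\end{equation}

Finally let $I_0=[\frac12,\frac32]$, $J_0=-I_0$ and $\kappa(u)=u\ln(3/u)$. For $x,x'\in I_0$, $y,y'\in J_0$ and $\zeta,\zeta'\in[0,1]$, direct integration gives
\begin{equation}\label{e-int}
\begin{aligned}
\|(k_x-k_{x'})(k_y-k_{y'})\|_1&\prec\kappa(|x-x'||y-y'|),&\|(k_x-k_{x'})k_y\|_1&\prec\kappa(|x-x'|),\\
\|\psi_\zeta-\psi_{\zeta'}\|_1&\prec\kappa(|\zeta-\zeta'|),&\int_{d(w,\ii)>r}|\psi_\zeta|&\prec e^{-r/2}.
\end{aligned}
\end{equation}
The roles of $I_0$ and $J_0$ may be exchanged.

\section{PGT from exponential sums}\label{s-red}

This section reduces Theorem \ref{mt-1} to Theorem \ref{mt-high} and the following statement. Put $\Er(y)=\pi_X(e^y)-\Li(e^y)$, $\sB_g=\sA_g\cap\{\lambda_1\geq\frac14-\eps^2\}$ and
\[
D_L(T)=\int\eta(x-L)e^{\ii Tx}\,d\Er(x)=S_L(T)-\int\eta(x-L)e^{\ii Tx}\frac{e^x}x\,dx .
\]

\begin{theorem}\label{t-low}
If $L\geq\frac1{11}\ln g$ and $0\leq T\leq e^{\eps L}$, then $\E[\mathbf 1_{\sB_g}|D_L(T)|]\prec e^{(\frac12+7\eps)L}$.
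\end{theorem}

The shortest lengths are treated directly. Let $L_0=\lfloor\frac1{10}\ln g\rfloor$.

\begin{lemma}\label{l-small}
If $\omega(g)\to\infty$, then with probability tending to one, $|\Er(y)|\leq\omega(g)e^{(\frac12+\eps)y}$ for all $y\in[\ln2,L_0]$.
\end{lemma}

\begin{proof}
For an interval $I\subset[0,L_0+1]$, let $n(I)$ count the unoriented simple non-separating closed geodesics with length in $I$, and let $\mathfrak m(I)=\int_I\frac{\cosh x-1}xdx$. Mirzakhani's integration formula \cite{Mirz07}, \eqref{e-vol1}, \eqref{e-vol2} and Theorem \ref{t-known}(4) give
\[
\E[n(I)]=\mathfrak m(I)\big(1+O(L_0^2/g)\big),\qquad\E[n(I)(n(I)-1)]=\mathfrak m(I)^2+O(e^{3L_0}/g).
\]
Hence $\E[(n(I)-\mathfrak m(I))^2]\leq\mathfrak m(I)+1$.

Define $y_j$ by $\mathfrak m([0,y_j])=j$, for the integers $j\geq0$ such that $y_j\leq L_0+1$. For $j\leq2^k$, the interval $(0,j]$ is a union of dyadic intervals, at most one of each length. By Cauchy--Schwarz,
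\[
\E\Big[\max_{j\leq2^k}\big(n([0,y_j])-j\big)^2\Big]\prec(k+1)^22^k .
\]
So $\sup_{j\geq1}j^{-\frac12-\eps}|n([0,y_j])-j|$ has bounded second moment. By monotonicity of $n$ and $\mathfrak m$, so does $\sup_{y\leq L_0}e^{-(\frac12+\eps)y}|n([0,y])-\mathfrak m([0,y])|$. Now $2\mathfrak m([0,y])=\Li(e^y)+O(y)$ for $y\geq\ln2$. Also $\pi_X(e^y)=2n([0,y])$ for $y\leq L_0$ on the event of Theorem \ref{t-known}(2). Markov's inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-1}]
For $T\geq e^{\eps L}$, repeated integration by parts gives $D_L(T)=S_L(T)+O(1)$. Put $\mathcal I_L=\int_0^{e^L}|D_L(T)|\frac{dT}{1+T}$. Theorems \ref{mt-high} and \ref{t-low} give $\E[\mathbf 1_{\sB_g}\mathcal I_L]\prec Le^{(\frac12+7\eps)L}$. After removing from $\sB_g$ a set of probability $\prec\sum_{L\geq L_0}Le^{-\eps L}=o(1)$, we therefore have
\[
\mathcal I_L\leq e^{(\frac12+8\eps)L}\qquad\text{for all integers }L\geq L_0 .
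\]

Let $I\subset[L-1,L+1]$ be an interval. The Beurling--Selberg functions \cite[Chapter 1]{Mon94} satisfy $f_-\leq\mathbf 1_I\leq f_+$ and $\int(f_+-f_-)\prec e^{-L}$, and $\widehat f_\pm$ are supported in $[-e^L,e^L]$. In particular $\widehat f_\pm(T)\prec(1+|T|)^{-1}$. The measure $\eta(x-L)\,d\Er(x)$ is a positive measure minus one with density $\prec e^L$. So Fourier inversion gives
\[
\Big|\int_I\eta(x-L)\,d\Er(x)\Big|\leq\max_\pm\Big|\int f_\pm(x)\eta(x-L)\,d\Er(x)\Big|+O(1)\prec\mathcal I_L+1 .
\]
Summing over the integers $L\in[L_0,y+1]$, we obtain $\Er(y)-\Er(L_0)\prec e^{(\frac12+8\eps)y}$ for all $y\geq L_0$.

Combine this with Lemma \ref{l-small} for $\omega/2$. With probability at least $1-Cs-o(1)$, we get $|\Er(y)|\leq\omega(g)e^{(\frac12+8\eps)y}$ for all $y\geq\ln2$. Since $s$ and $\eps$ are arbitrary, the theorem follows.
\end{proof}

\section{Low frequencies}\label{s-low}

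Here we prove Theorem \ref{t-low}. The trace formula gives it up to a factor $g$. To remove this factor, we use the same crude bound in a much smaller genus and then interpolate.

\begin{lemma}\label{l-expand}
Fix $A>0$. There are $J$ and $h_0$ with the following property. Let $\Lambda\geq1$, and let $w$ be a measurable function supported in $(0,\Lambda]$ with $|w(\ell)|\leq1+\ln^+(1/\ell)$. Then there is a polynomial $P$ of degree $<J$ such that
\[
\Eh\Big[\Big|\sum_{\gamma\in\sP}w(\ell_\gamma)\Big|^2\Big]=P(1/h)+O(1)\qquad\text{for all }h\geq\max\{h_0,e^{\Lambda/A}\}.
\]
The implied constant depends only on $A$.
\end{lemma}

\begin{proof}
Expand the square. A pair $(\gamma,\gamma')$ fills a set $Y$ made of one or two parts. Each part is a simple closed geodesic or a subsurface as in Theorem \ref{t-known}(5) with $l=2\Lambda$.

Consider first the pairs for which some part has area $\geq2\pi m$. By \eqref{e-buser} they contribute $\prec(he^\Lambda\sigma(X))^2$, and they exist with probability $\prec_m\Lambda e^{8\Lambda}h^{-m}$. By Cauchy--Schwarz and Theorem \ref{t-known}(1), their expected contribution is $O(1)$ for a suitable $m=m(A)$.

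For the other pairs, cut $X$ along the boundary geodesics of $Y$ and along its parts that are simple geodesics. These curves are bounded in number and have total length $\leq4\Lambda$. Sort the pairs by two sets of data. The first consists of the gluing pattern of the pieces, the position of $Y$ in this pattern and the topological type of $Y$; it has boundedly many values. The second consists of the genera $h_1,\dots,h_q$ of the pieces outside $Y$. We use Mirzakhani's integration formula in its form for functions of the geometry of the pieces \cite{Mirz07,AM23}. It shows that each class contributes
\begin{equation}\label{e-class}
\frac c{V_h}\int_{|x|\leq4\Lambda}M(x)\prod_{i=1}^qV_{h_i,n_i}(x^{(i)})\;x_1\cdots x_n\,dx .
\end{equation}
Here $x$ lists the lengths of the cutting curves, $x^{(i)}$ lists those bounding the $i$-th piece, and $c$ is a bounded symmetry factor. The function $M(x)$ is the integral, over the moduli space of $Y$ with these boundary lengths, of the sum of $w(\ell_\gamma)\overline{w(\ell_{\gamma'})}$ over the pairs filling $Y$. It does not depend on $h$.

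By \eqref{e-buser} applied to doubles, there are $\prec e^{2\Lambda}$ such pairs. By the collar lemma, $w\prec\Lambda$ on any curve crossed by $\gamma\cup\gamma'$. On the remaining curves the singularity of $w$ is integrable. As the volumes are polynomials, $\int|M|\,x_1\cdots x_n\,dx\prec e^{3\Lambda}$. So by \eqref{e-vol1}, the term \eqref{e-class} is $\prec e^{7\Lambda}V_h^{-1}\prod V_{h_i,n_i}$.

Put $\chi_i=2h_i-2+n_i$, with $\chi_1$ the largest, and $\chi=\sum\chi_i$. Then $2h-O(1)\leq\chi\leq2h-2$. If $\chi-\chi_1\geq m'$, then
\[
\prod\chi_i!\leq\chi_1!\,(\chi-\chi_1)!\prec_{m'}(2h-2)!\,h^{-m'}.
\]
By \eqref{e-vol2}, all these classes together contribute $\prec_{m'}e^{7\Lambda}h^{q+2-m'}$. This is $O(1)$ for a suitable $m'=m'(A)$.

Boundedly many families of classes remain. In each of them $h_2,\dots,h_q$ and $h-h_1$ are fixed, and $c$ is constant for $h\geq h_0$. Expand $V_{h_1,n_1}(x^{(1)})/V_h$ in powers of $1/h$ by \eqref{e-vol2} and \eqref{e-vol3}. No positive power of $h$ occurs, because $\chi_1\leq2h-2$. Thus \eqref{e-class} is a polynomial in $1/h$ of degree $<J$, up to an error $O_J(e^{8\Lambda}h^{-J})$. Take $J\geq8A$.
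\end{proof}

\begin{proposition}\label{p-var}
Fix $A>0$ and $\beta\in(0,1)$. Let $\vph\in C_c^\infty(\R)$ be even and supported in $[-A\ln g,A\ln g]$. Assume that $|\widehat\vph(r)|\leq(1+|r|)^{-4}$ on $\R\cup\ii[-\frac12,\frac12]$. Then $\E[|\sG(\vph)|^2]\prec g^{2\beta}$.
\end{proposition}

\begin{proof}
By \eqref{e-trace}, \eqref{e-weyl} and Theorem \ref{t-known}(1), we have $\Eh[|\sG(\vph)|^2]\prec h^2$ in every genus $h$. Since $|\vph|\leq1$, we may write $\sG(\vph)=\sum_\sP w(\ell_\gamma)$ with $w(\ell)\prec1+\ln^+(1/\ell)$. Let $h_*=\lceil g^\beta\rceil$. Lemma \ref{l-expand}, applied with $A/\beta$, gives a polynomial $P$ of degree $<J$ such that $\Eh[|\sG(\vph)|^2]=P(1/h)+O(1)$ for $h\geq h_*$.

Hence $P\prec h_*^2$ at the points $\frac1{h_*},\frac1{2h_*},\dots,\frac1{Jh_*}$. By Lagrange interpolation, $P\prec h_*^2$ on all of $[0,1/h_*]$. This interval contains $1/g$.
\end{proof}

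\begin{proof}[Proof of Theorem \ref{t-low}]
Take $\vph(x)=\frac{2\sinh(x/2)}x\,\eta(|x|-L)e^{\ii T|x|}$. Four integrations by parts give
\begin{equation}\label{e-hat}
\widehat\vph(r)\prec e^{(\frac12+|\im r|+4\eps)L}(1+|r|)^{-4}\qquad(|\im r|\leq\tfrac12).
\end{equation}
The terms $k=1$ of $\sG(\vph)$ add up to $S_L(T)$. On $\sB_g$ the others contribute $\prec\pi_X(e^{(L+1)/2})$, which we bound by (R3). Also $\widehat\vph(\ii/2)=\int\eta(x-L)e^{\ii Tx}\frac{e^x-e^{-x}}xdx$. So on $\sB_g$,
\[
D_L(T)=\sG(\vph)-\widehat\vph(\ii/2)+O\big(e^{(\frac12+\eps)L}\big).
\]
On $\sB_g$ we have $|\im r_j|\leq\eps$ for $j\geq1$. Hence \eqref{e-trace}, \eqref{e-weyl} and \eqref{e-hat} give $D_L(T)\prec ge^{(\frac12+5\eps)L}$. This suffices if $L\geq\eps^{-1}\ln g$.

Now let $L\leq\eps^{-1}\ln g$. Choose a polynomial $p$ of degree $O(L)$ with $0\leq p\leq1$ on $[-1,\cosh\frac12]$, such that
\[
p\geq1-e^{-20L}\ \text{ on }[-1,\cosh\eps],\qquad p\leq e^{-20L}\ \text{ on }[\cosh2\eps,\cosh\tfrac12].
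\]
A Bernstein polynomial of a step function has these properties, by Hoeffding's inequality. Define $\vph_1$ by $\widehat\vph_1(r)=p(\cos r)\widehat\vph(r)$. It is even, smooth and supported in $|x|\prec L$. Since $g\leq e^{11L}$, the trace formula shows that $\sG(\vph)-\widehat\vph(\ii/2)=\sG(\vph_1)+O(1)$ on $\sB_g$. Moreover $\widehat\vph_1(r)\prec e^{(\frac12+6\eps)L}(1+|r|)^{-4}$ on $\R\cup\ii[-\frac12,\frac12]$. Proposition \ref{p-var} with $\beta=\eps/11$ gives $\E[|\sG(\vph_1)|]\prec e^{(\frac12+7\eps)L}$.
\end{proof}

\section{High frequencies}\label{s-high}

We now derive Theorem \ref{mt-high} from Theorem \ref{mt-count}. Lift the holonomy to $\mathrm{SL}_2(\R)$ over the Teichm\"uller space $\T_g$. Let $t_\alpha$ be the trace of a free homotopy class $\alpha$, so that $|t_\alpha|=2\cosh(\ell_\alpha/2)$. For non-trivial $\alpha$, define
\[
H_\alpha=\{\ln|t_\alpha|,\,\cdot\,\}=\tfrac12\tanh(\ell_\alpha/2)\,\{\ell_\alpha,\,\cdot\,\},
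\]
where the bracket is the Weil--Petersson Poisson bracket. These vector fields are Hamiltonian, so they are divergence free. The mapping class group permutes them.

\begin{lemma}\label{l-deriv}
Fix $j\geq1$. At a point where $\sys(X)\geq s$, we have $H_{\alpha_1}\cdots H_{\alpha_j}\ell_\gamma\prec\Lambda^{2j}$, where $\Lambda=1+\ell_\gamma+\sum\ell_{\alpha_i}$.
\end{lemma}

\begin{proof}
For transverse representatives, Goldman's formula \cite{Gol86} states that
\[
\{t_\alpha,t_\beta\}=c\sum_{z\in\alpha\cap\beta}\pm\big(t_{\alpha_z\beta_z}-t_{\alpha_z\beta_z^{-1}}\big),
\]
where $c$ is universal and the loops are multiplied at $z$. The bracket vanishes if $\alpha,\beta$ are powers of one class. Otherwise use the geodesics on $X$. Cutting them into arcs shorter than $s/2$ shows that they cross $\prec\ell_\alpha\ell_\beta$ times. Each product has length $\leq\ell_\alpha+\ell_\beta$.

By induction, $\{t_{\alpha_1},\{\dots\{t_{\alpha_j},t_\gamma\}\dots\}\}\prec\Lambda^{2j}|t_\gamma t_{\alpha_1}\cdots t_{\alpha_j}|$ at $X$. Call such a bracket, divided by the product of its traces, a normalized bracket of order $j$. Applying $H_\alpha$ to it gives a normalized bracket of order $j+1$, minus its products with $j+1$ normalized brackets of order one. So $H_{\alpha_1}\cdots H_{\alpha_j}\ln|t_\gamma|\prec\Lambda^{2j}$. Finally, $\ell_\gamma$ is a function of $\ln|t_\gamma|$ with bounded derivatives on $\ell_\gamma\geq s$.
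\end{proof}

The next lemma says that curves of logarithmic length detect every tangent vector.

\begin{lemma}\label{l-detect}
Let $\sys(X)\geq s$, $q\in\sQ$ and $\mu=(\im w)^2\,\overline q$. Then
\[
\|q\|_\infty\prec\max_{\ell_\alpha\leq100\ln g}|d\ell_\alpha(\mu)| .
\]
\end{lemma}

\begin{proof}
After scaling and conjugating, $\|q\|_\infty=|q(\ii)|=1$. We measure distances on $\partial\HH$ by the angle seen from $\ii$.

\emph{Step 1: some cross-ratio moves.} Let $q$ be any holomorphic function on $\HH$ normalized in this way. Suppose that $\re\int_\HH\mu\,\nu_{x,x'}\nu_{y,y'}=0$ for all quadruples of distinct points. The function $F(z)=\int_\HH\mu\psi_z$ is holomorphic in the lower half-plane, continuous up to $\R$, and $O(|z|\ln|z|)$ at infinity. It vanishes at $0$ and $1$. Since $\psi_z\,dw^2=(z-1)\nu_{z,0}\nu_{1,\infty}$, it is purely imaginary on $\R$. By reflection and Liouville's theorem, $F=0$. But $F'''(z)=6\int_\HH\mu(w)(w-z)^{-4}$ is a non-zero multiple of $\overline{q(\bar z)}$, by the Bers reproducing formula \cite{IT92}. This is a contradiction.

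The normalized $q$ form a compact family for locally uniform convergence, and the integral is jointly continuous in $q$ and the quadruple. So there are universal $c_0,\theta_0>0$ with the following property. For each $q$ there are four disjoint arcs of radius $\theta_0$ such that, for $x,x',y,y'$ in the respective arcs, $d\ln[x,x';y,y'](\mu)$ has constant sign and modulus $\geq c_0$. Decreasing $\theta_0$, we may assume that the half-planes over these arcs are at distance $\geq1$ from each other.

\emph{Step 2: each arc contains both fixed points of some $a\in\Gamma$ with $d(\ii,a\ii)\leq14r$, where $r=\ln(4g)$.} By (R1), only $O(e^{3r})$ elements move $\ii$ by at most $3r$. Choose $x$ in the middle half of the arc at distance $\succ e^{-3r}$ from the fixed points of the non-trivial ones. Let $w$ be the point at distance $6r$ from $\ii$ in the direction of $x$.

A disc of radius $r$ has larger area than $X$, so $d(w,aw)\leq2r$ for some $a\neq1$. Then $\ell_a\leq2r$ and $d(\ii,a\ii)\leq14r$. By (R1) the axis of $a$ passes within $r+O(1)$ of $w$, so it has an endpoint within $O(e^{-5r})$ of $x$. The choice of $x$ forces $d(\ii,a\ii)>3r$. The axis is therefore at distance $\geq r/2$ from $\ii$, and its endpoints are within $O(e^{-r/2})$ of each other.

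\emph{Step 3.} Choose such elements $a,a',b,b'$ for the four arcs. Let $D_{ab}\geq1$ be the distance between the axes of $a$ and $b$. For one choice of sign,
\[
\cosh\frac{\ell_{ab^{\pm1}}}2=\cosh\frac{\ell_a}2\cosh\frac{\ell_b}2+\sinh\frac{\ell_a}2\sinh\frac{\ell_b}2\cosh D_{ab}.
\]
These three lengths lie in $[s,100\ln g]$. Differentiating shows that $d\ln\sinh D_{ab}$ is a combination of their differentials with bounded coefficients. In terms of the fixed points,
\[
\sinh^2D_{ab}=\frac{4\prod_{\sigma,\tau=\pm}|a^\sigma-b^\tau|}{|a^+-a^-|^2\,|b^+-b^-|^2}.
\]
It follows that
\[
\ln\frac{\sinh D_{ab}\,\sinh D_{a'b'}}{\sinh D_{ab'}\,\sinh D_{a'b}}=\frac12\sum_{\sigma,\tau=\pm}\ln[a^\sigma,a'^\sigma;b^\tau,b'^\tau].
\]
By Step 1, the derivative of the right side along $\mu$ has modulus $\geq2c_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt-high}]
Put $B=T^{1/3}$ and $p=\lceil L^3\rceil$. Fix a smooth $\theta:\R\to[0,1]$ which equals $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. At a point with $\sys(X)\geq s$, there are at most $e^p$ classes of length $\leq L^2$. At such a point define
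\[
|F|_j=\max\big\{B^{-i}|H_{\alpha_1}\cdots H_{\alpha_i}F|;\ 0\leq i\leq j,\ \ell_{\alpha_1},\dots,\ell_{\alpha_i}\leq L^2\big\}.
\]
Below, $j$ is bounded in terms of $\eps$, and $L^{O(1)}$ may depend on $j$.

We use the following observation twice. Let $G=\sum_iu_i^{2p}$ have at most $e^p$ terms near the given point. Suppose that the $H$-derivatives of the $u_i$ of orders $1,\dots,j$ are at most $BL^{O(1)}$. H\"older's inequality gives $\sum_i|u_i|^{2p-k}\leq e^k(1+G)$ for $0\leq k\leq j+1$. So the chain rule gives
\begin{equation}\label{e-chain}
|G|_j+\sum_i|u_i^{2p-1}|_j\leq L^{O(1)}(1+G),\qquad|\theta(G)|_j\leq L^{O(1)}.
\end{equation}

\emph{A cutoff on $\M_g$.} Let $G_0$ be the sum of the $2p$-th powers of the functions
\[
2\theta\Big(\frac{\ell_\gamma}s\Big),\qquad
\theta\Big(\frac{\eps\ell_\gamma}{\ln g}\Big)\Big(\frac{e^{-(1+\eps)\ell_\gamma}}{(\ln g)^3}\Big)^{\frac1{2p}}\qquad(\gamma\in\sP)
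\]
and of the functions $2\theta(\ell_\gamma/4R)$ for non-simple $\gamma\in\sP$. Put $\chi=\theta(G_0)$. This is a smooth invariant function which equals $1$ on $\sA_g$. Its support in $\M_g$ is compact and consists of regular surfaces. By Lemma \ref{l-deriv} and \eqref{e-chain}, $|\chi|_j\leq L^{O(1)}$. It suffices to bound
\[
\E[\chi|S_L(T)|^2]=\E\Big[\sum_{\gamma,\gamma'\in\sP}Fe^{\ii Tf}\Big],\qquad
f=\ell_\gamma-\ell_{\gamma'},\quad F=\chi\,\eta(\ell_\gamma-L)\eta(\ell_{\gamma'}-L).
\]
For each pair, and each non-trivial class $\alpha$, set $u_\alpha=B\,\theta(2\ell_\alpha/L^2)H_\alpha f$. Let $G=\sum_\alpha u_\alpha^{2p}$, and split $F=F\theta(G)+F_0$.

\emph{The nearly stationary part.} Where $F\theta(G)\neq0$, we have $|H_\alpha f|\leq2/B$ whenever $\ell_\alpha\leq L^2/2$. Put $q=\ii(\Theta_\gamma-\Theta_{\gamma'})$ and $\mu=(\im w)^2\overline q$. The Weil--Petersson form is the K\"ahler form of the $L^2$ metric. So by \eqref{e-var}, $\{\ell_\alpha,f\}$ is a universal non-zero multiple of $d\ell_\alpha(\mu)$. Lemma \ref{l-detect} gives $\|q\|_\infty\prec T^{-1/3}$, so \eqref{e-pair} holds. By Theorem \ref{mt-count}, $\sum_{\gamma,\gamma'}F\theta(G)\leq e^{(1+2\eps)L}$ at every point.

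\emph{The remaining part.} On the support of $F_0$ we have $G\geq1$. There the functions $c_\alpha=B\,\theta(2\ell_\alpha/L^2)u_\alpha^{2p-1}/G$ satisfy $\sum c_\alpha H_\alpha f=1$, and $\sum|c_\alpha|_j\leq BL^{O(1)}$ by \eqref{e-chain}. Define
\[
F_{k+1}=\frac\ii T\sum_\alpha H_\alpha(c_\alpha F_k).
\]
The vector field $\sum_{\gamma,\gamma'}e^{\ii Tf}F_k\sum_\alpha c_\alpha H_\alpha$ is a locally finite sum. It is invariant and has compact support in $\M_g$. Its divergence is $\ii T\sum_{\gamma,\gamma'}e^{\ii Tf}(F_k-F_{k+1})$. Hence $\E[\sum_{\gamma,\gamma'}F_ke^{\ii Tf}]$ does not depend on $k$.

Now $|F_{k+1}|_j\leq T^{-1}B^2L^{O(1)}|F_k|_{j+1}$, so $|F_k|\leq L^{O(1)}e^{-k\eps L/3}$. By \eqref{e-buser}, at most $e^{30L}$ pairs contribute at any point. For $k=\lceil100/\eps\rceil$ the remaining part is therefore at most $1$.
\end{proof}

\section{Counting pairs of logarithmic length}\label{s-short}

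The first case of Theorem \ref{mt-count} is the following.

\begin{proposition}\label{p-short}
Fix $A>0$. If $X$ is regular and $\frac1{11}\ln g\leq L\leq A\ln g$, then $\sN(X,L)\leq L^{O(1)}e^{(1+\eps)L}$.
\end{proposition}

Let $(\gamma_1,\gamma_2)$ satisfy \eqref{e-pair}, and put $r=2\ln L$. A \emph{strand} is a lift of $\gamma_i$ to $\HH$, labelled by $i$.

For each $i$ choose a unit speed lift $\tilde\gamma_i:\R\to\HH$. Order the \emph{times} $(i,u)$, $0\leq u\leq\ell_{\gamma_i}$, lexicographically. Call $(i,u)$ \emph{old} if there are a time $(j,v)\leq(i,u)$, called a \emph{witness}, and an element $a\in\Gamma$ such that
\[
(j,a)\neq(i,1),\qquad d\big(\tilde\gamma_i(u),a\tilde\gamma_j(v)\big)\leq4r .
\]
The old times form a closed set which contains $(i,\ell_{\gamma_i})$.

On each curve we mark some old times, beginning with the first one. After marking $u$, we mark the last old time in $(u,u+R/10]$ if there is one, and call the gap \emph{short}. Otherwise we mark the next old time, and call the gap \emph{fresh}. The interval before the first old time is also called fresh. Any two consecutive steps advance by more than $R/10$, so there are $O(1)$ marked times. The interior of a fresh interval contains no old time.

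\begin{lemma}\label{l-fresh}
The fresh intervals have total length at most $L+O(r)$.
\end{lemma}

\begin{proof}
By (R1), at most $O(Le^\rho)$ strands pass within distance $\rho$ of a given point. So the strands at distance $>r$ contribute $O(Le^{-r})=o(1)$ to the pointwise norm of $\Theta_{\gamma_1}-\Theta_{\gamma_2}$. A strand through the point contributes a term of norm $1$. By \eqref{e-pair}, each point of a strand is therefore within $r$ of another strand.

For an open fresh interval $I$ of $\gamma_i$, let $\Omega_I$ be the set of points within $2r$ of $\tilde\gamma_i(\R)$ which project orthogonally into $\tilde\gamma_i(I)$. These sets embed disjointly in $X$, since an overlap would make an interior time of a fresh interval old.

Let $I'$ be $I$ with length $3r$ removed at both ends. The points of $\tilde\gamma_i(I')$ within $r$ of a given other strand form a segment, say of length $l>0$. That strand then has a subsegment of length $\geq l-2r$ within distance $r$ of this segment. Extending it by $r$ at both ends gives a subsegment of length $\geq l$ inside $\Omega_I$. The segments cover $\tilde\gamma_i(I')$. So all strands, including $\tilde\gamma_i$, have total length $\geq2|I|-6r$ in $\Omega_I$. Hence $\sum_I(2|I|-6r)\leq\ell_{\gamma_1}+\ell_{\gamma_2}\leq2L+2$.
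\end{proof}

\begin{proof}[Proof of Proposition \ref{p-short}]
Fix a maximal $1$-separated subset of $X$ and lift it to a net in $\HH$. For $w\in\HH$ choose, equivariantly, a net point $[w]$ within distance $1$. A ball of radius $\rho$ contains $O(e^\rho)$ net points.

For each $i$, record the sequence of points $[\tilde\gamma_i(u)]$, where $u$ runs through $0$ and the marked times, up to the action of $\Gamma$. The record determines $\gamma_i$, because the element taking its first point to its last represents $\gamma_i$. The broken geodesic through the recorded points stays within distance $1$ of $\tilde\gamma_i$.

At a cost $L^{O(1)}$, fix the integer parts of the marked times and of one witness for each, their order, and the types of the gaps. We reveal the record in order. We claim that a short gap allows $L^{O(1)}$ choices, and that a fresh interval $I$ allows $L^{O(1)}e^{(1+\eps)|I|}$ choices. By Lemma \ref{l-fresh}, this proves the proposition. The claim is clear for a fresh gap between two marked times.

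\emph{A short gap from $w_0$ to $w'$.} Suppose that the witness for $w'$ lies in the part already revealed. Then $[w']$ projects to within $4r+2$ of known broken geodesics of length $O(L)$. This leaves $L^{O(1)}$ choices for its projection. By Lemma \ref{l-tangle}, each has $O(R)$ lifts within $R/10+2$ of $[w_0]$.

Otherwise the witness is a point $w$ of the segment from $w_0$ to $w'$, and $d(w',aw)\leq4r$ with $a\neq1$. Then $a$ moves $[w_0]$ by at most $R$, so there are $O(R)$ choices for $a$. By (R1), the segment from $w$ to $aw$ passes within $O(1)$ of the axis of $a$. So some point between $w$ and $w'$ is within $4r+O(1)$ of a point $z$ of this axis. By convexity, $w$ is within $4r+O(1)$ of the segment from $[w_0]$ to $z$. As $z$ is within $R$ of $[w_0]$, there are $L^{O(1)}$ choices for $[w]$, and hence for $[w']$.

\emph{An initial interval from $\tilde\gamma_i(0)$ to $w'=\tilde\gamma_i(u)$.} If $i=2$ and the witness lies on $\gamma_1$, there are $L^{O(1)}$ choices for the projection of $[w']$. There are then $O(e^u)$ choices for $[\tilde\gamma_i(0)]$.

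Otherwise the witness is $w=\tilde\gamma_i(v)$ with $v\leq u$, and $a\neq1$ moves $[w]$ by at most $l=u-v+4r+2$. So $[w]$ is within $(l-\ell_a)/2+O(1)$ of the axis of $a$. For a given conjugacy class of $a$, there are thus $O(le^{(l-\ell_a)/2})$ pairs $([w],a)$ modulo $\Gamma$. Summing over the classes by (R1) and (R3) gives $L^{O(1)}e^{(1+\eps)l}$ pairs. There are then $L^{O(1)}$ choices for $[w']$ and $O(e^v)$ choices for $[\tilde\gamma_i(0)]$. This proves the claim.
\end{proof}

\section{Counting long pairs}\label{s-long}

Throughout this section $X$ is regular. For $b\in\PSL_2(\R)$, $x\in I_0$ and $y\in J_0$, put
\[
\Phi_b(x,y)=\Phi_b(y,x)=\Theta b_*(k_xk_y-k_1k_{-1})\in\sQ .
\]
This depends on $b$ only through $\Gamma b$. Let $\xi$ be a standard Gaussian vector in $\sQ$, so that $\mathbb E\,e^{\ii\langle\xi,q\rangle}=e^{-\|q\|^2/2}$. Let $U_{b,N}:L^2(J_0)\to L^2(I_0)$ be the random operator with kernel $e^{\ii N\langle\xi,\Phi_b(x,y)\rangle}$. The central estimate says that its norm is almost as small as for the Fourier kernel $e^{\ii Nxy}$.

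\begin{theorem}\label{t-op}
Fix $\beta\in(0,\frac1{10})$ and $n\geq1$. For all $b$ and all $N\geq3$,
\[
\big(\mathbb E\|U_{b,N}\|^n\big)^{1/n}\leq g\,N^{-\frac12+2\beta}.
\]
\end{theorem}

We first show how this finishes the count.

\subsection{A transfer matrix}

\begin{proof}[Proof of Theorem \ref{mt-count}]
Let $m=\lceil8/\eps\rceil$ and $A=(4m+8)/\eps$. By Proposition \ref{p-short} we may assume that $L\geq A\ln g$. Put $N=e^{L/m}$.

\emph{Coding.} Identify $\PSL_2(\R)$ with the unit tangent bundle of $\HH$, using as base vector the tangent at $\ii$ to the geodesic from $-1$ to $1$. Fix a left invariant metric and a small universal $\eps_0>0$. Let $\mathcal V$ be a maximal $\eps_0$-separated subset of $\Gamma\backslash\PSL_2(\R)$, and call the lifts of its elements \emph{frames}. By (R1), $\#\mathcal V\prec g$, and $O(1)$ frames are based in any unit ball.

Let $\gamma\in\sP$ with $|\ell_\gamma-L|\leq1$, and regard $\gamma$ as an element of $\Gamma$. Choose frames $b_j$, $j\in\Z$, within $\eps_0$ of the tangent vectors to its axis at the times $j\ell_\gamma/m$, with $b_{j+m}=\gamma b_j$. Regard the orbit $e_j=\Gamma(b_j,b_{j+1})$ as an edge from $\Gamma b_j$ to $\Gamma b_{j+1}$. The edges arising from all such $\gamma$ form a directed graph on $\mathcal V$. The closed path $(e_1,\dots,e_m)$ determines $\gamma$.

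For an edge $e=\Gamma(b,b')$, put $x(e)=b^{-1}b'(\infty)$ and $y(e)=b'^{-1}b(\infty)$. The point $o_j=b_j(\infty)$ projects to the axis near time $j\ell_\gamma/m$. Hence $|x(e)-1|<\frac14$ and $|y(e)+1|<\frac14$. Moreover $b^{-1}b'(\ii)$ is within $O(1)$ of the point at distance $\ln N$ from $\ii$ in the direction of $x(e)$. So the intervals $I(e)=x(e)+[0,\frac1N]$ have bounded overlap as $e$ runs over the edges leaving a vertex. The same holds for $J(e)=y(e)+[0,\frac1N]$ and the edges entering a vertex. In particular there are $O(gN)$ edges.

\emph{Decomposition of $\Theta_\gamma$.} Put $\nu_j=\nu_{o_{j+1},o_j}$ and $\tau_j=b_{j*}(k_1k_{-1}dw^2)$. The series $\sum\nu_j=\nu_{\gamma^+,\gamma^-}$ and $\sum\tau_j$ converge geometrically on compact sets. Hence
\[
\nu_{\gamma^+,\gamma^-}^2=\sum_{j\in\Z}\Big((\nu_j^2-\tau_j-\tau_{j+1})+2(\nu_{j-1}\nu_j+\tau_j)+2\sum_{i\geq2}\nu_j\nu_{j+i}\Big).
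\]
In the first bracket the double poles cancel, so it is integrable. Its Poincar\'e series depends only on $e_j$; call it $q(e_j)$. The second bracket is $-b_{j*}(k_xk_y-k_1k_{-1})$ with $x=x(e_j)$ and $y=y(e_{j-1})$. For the last sum, use the coordinate in which the axis runs from $0$ to $\infty$, so that $|o_j|\asymp e^{j\ell_\gamma/m}$. M\"obius invariance and \eqref{e-int} give $\|\nu_j\nu_{j+i}\|_1\prec\kappa(e^{-(i-1)\ell_\gamma/m})$.

The summand is equivariant under $j\mapsto j+m$. So $\Theta_\gamma$ is the Poincar\'e series of the sum over one period, and in the norm of $\sQ$,
\begin{equation}\label{e-decomp}
\Theta_\gamma=\sum_{j=1}^m\big(q(e_j)-2\Phi_{b_j}(x_j,y_j)\big)+O(L/N).
\end{equation}
By \eqref{e-int}, this holds for all $x_j\in I(e_j)$ and $y_j\in J(e_{j-1})$.

\emph{The matrix.} Put $N_1=N/L^2$. If $e$ ends at the vertex $\Gamma b$ where $e'$ starts, set
\[
M(e,e')=e^{-\ii N_1\langle\xi,q(e')\rangle/2}\,N^2\int_{I(e')}\int_{J(e)}e^{\ii N_1\langle\xi,\Phi_b(x,y)\rangle}\,dy\,dx .
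\]
Set $M(e,e')=0$ otherwise. Expand $\mathbb E|\tr M^m|^2$ as a sum over pairs of closed paths. Each term is an average of $\exp(-N_1^2\|v-v'\|^2/8)$, where $v$ and $v'$ are the sums in \eqref{e-decomp} for the two paths. So all terms are positive. A pair satisfying \eqref{e-pair} has $\|\Theta_\gamma-\Theta_{\gamma'}\|\leq\sqrt{4\pi g}\,e^{-\eps L/4}\leq1/N$, so its term is at least $\frac12$. Thus
\[
\sN(X,L)\leq2\,\mathbb E|\tr M^m|^2\prec(gN)^2\,\mathbb E\|M\|^{2m}.
\]
The matrix $M$ has one block for each vertex, and different blocks share no row or column. By bounded overlap, the block at $\Gamma b$ has norm $\prec N\|U_{b,N_1}\|$. Theorem \ref{t-op} with $\beta=\eps/8$ and $n=2m$ now gives
\[
\sN(X,L)\prec g^3N^2\big(gLN^{\frac12+2\beta}\big)^{2m}\leq(gL)^{2m+3}e^{(1+\eps)L}.
\]
Since $g^{2m+3}\leq e^{\eps L/2}$, the theorem follows.
\end{proof}

The rest of the paper proves Theorem \ref{t-op}. Let $\delta$ be a power of $2$ with $\delta\asymp e^{-R/4}=g^{-1/64}$.

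\subsection{One scale}
In this subsection $\zeta_1,\zeta_2,\dots$ are independent and uniform in $[0,1]$.

\begin{lemma}\label{l-energy}
Fix $K\geq1$ and $\beta\in(0,\frac1{10})$, and let $\Sigma=\sum_{j=1}^{2K}(-1)^j\psi_{\zeta_j}$. For every $b\in\PSL_2(\R)$,
\[
\mathbb P\big(\|\Theta b_*\Sigma\|\leq\delta^{1-\beta}\big)\leq\delta^{(1-4\beta)K}.
\]
\end{lemma}

\begin{proof}
Conjugating $\Gamma$, we may take $b=1$. Let $\Gamma_0=\{a\in\Gamma;\ d(\ii,a\ii)\leq R\}$. It has $O(R)$ elements by Lemma \ref{l-tangle}. The rational function $f=\sum_{a\in\Gamma_0}a_*\Sigma$ is a sum of $O(R)$ simple fractions, with poles at the finite points among $a\zeta_j,a0,a1,a\infty$. The matrix entries of $a$ are $O(e^{R/2})$, so the residues are $O(e^R)$. The fraction for $a=1$ and $\zeta_j$ has residue $\pm1$.

Put $d_1=\delta^{1-3\beta}$ and $d_2=\delta^{1-2\beta}$. Call $j$ \emph{isolated} if the poles of all the other fractions are at distance $\geq d_1$ from $\zeta_j$. Suppose that $j$ is isolated. Let $w_0=\zeta_j+\ii d_2$ and $n=\lceil5/\beta\rceil$. Then
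\[
|f^{(n)}(w_0)|\geq n!\,d_2^{-n-1}\big(1-O(Re^R\delta^{\beta n})\big)\succ d_2^{-n-1}.
\]
By Cauchy's estimate, $\int_D|f|\succ d_2$ on the disc $D=\{|w-w_0|<d_2/2\}$. This disc has bounded hyperbolic radius and lies within $R/4+O(1)$ of $\ii$. Its translates by elements outside $\Gamma_0$ have bounded overlap and lie at distance $\geq3R/4-O(1)$ from $\ii$. So \eqref{e-int} gives $\int_D|\Theta\Sigma-f|\prec e^{-3R/8}\asymp\delta^{3/2}$. By \eqref{e-norms}, $\|\Theta\Sigma\|\succ d_2$, and hence $\|\Theta\Sigma\|>\delta^{1-\beta}$. It remains to bound the probability that no index is isolated.

For $a\neq1$, the set of $\zeta$ with $|a\zeta-\zeta|<d_1$ has measure $O(d_1)$. To see this, let $(c,c')$ be the bottom row of $a$ and put $t=c\zeta+c'$. Then
\[
\frac{d}{d\zeta}(a\zeta-\zeta)=t^{-2}-1,\qquad c\,(a\zeta-\zeta)=\tr a-t-t^{-1}.
\]
The first identity handles the $O(1)$ intervals on which $|t|$ stays away from $1$. If the set contains a point with $|t|$ sufficiently close to $1$, the second identity and (R1) force $|c|\succ1/d_1$. Then $\{\zeta;\,|t|\leq2\}$ has measure $O(d_1)$.

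So if $j$ is not isolated, one of two conditions holds. Either $\zeta_j$ lies in a fixed set of measure $O(Rd_1)$, or $\zeta_j$ is within $d_1$ of $\Gamma_0\zeta_{j'}$ for some $j'\neq j$. Choose one such condition for each $j$; there are $(2K)^{2K}$ choices. Drop one condition from each cycle of the partial map $j\mapsto j'$. The cycles are disjoint and have length $\geq2$, so at least $K$ conditions remain. We can now reveal the variables so that $\zeta_{j'}$ precedes $\zeta_j$ in every remaining condition. Each has conditional probability $O(Rd_1)$. The total probability is $O((Rd_1)^K)$, which is at most $\delta^{(1-4\beta)K}$.
\end{proof}

\begin{lemma}\label{l-ball}
Fix $K\geq1$, $\beta\in(0,\frac1{10})$ and $c>0$, and put $\delta_1=\delta(\ln g)^2$. For $1\leq j\leq2K$, let $b_j\in\PSL_2(\R)$ and let $c_j$ be real with $c\leq|c_j|\leq1$. Then for every affine subspace $W\subset\sQ$ of dimension $\leq4K$,
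\[
\mathbb P\Big(\dist\Big(\sum_{j=1}^{2K}c_j\Theta b_{j*}\psi_{\zeta_j},\,W\Big)\leq\delta_1\Big)\leq\delta^{(1-\beta)K}.
\]
\end{lemma}

\begin{proof}
Let $W_0$ be the direction of $W$, and let $\Pi$ be the orthogonal projection onto $W_0^\perp$. Put $\phi_j(\xi)=\int_0^1\exp\big(\ii c_j\langle\xi,\Pi\Theta b_{j*}\psi_\zeta\rangle/\delta_1\big)d\zeta$ and $K'=\lceil16K/\beta\rceil$. By H\"older's inequality, the probability is at most
\begin{equation}\label{e-holder}
2\,\mathbb E\,e^{-\dist^2/2\delta_1^2}\leq2\,\mathbb E\prod_j|\phi_j(\xi)|\leq2\prod_j\big(\mathbb E|\phi_j(\xi)|^{2K'}\big)^{1/2K'}.
\end{equation}
We have $\mathbb E|\phi_j|^{2K'}=\mathbb E\,e^{-\|\Pi v\|^2/2\delta_1^2}$, where $v=c_j\Theta b_{j*}\sum_{i=1}^{2K'}(-1)^i\psi_{\zeta_i}$.

Since $\|v\|\prec1$, there is a fixed set of $O(\delta^{-4K})$ points $w\in W_0$, one of which is within $\delta_1$ of $v-\Pi v$. Hence
\[
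e^{-\|\Pi v\|^2/2\delta_1^2}\leq2\sum_we^{-\|v-w\|^2/2\delta_1^2}.
\]
The characteristic function of $v$ is non-negative, so the expectation of each term on the right is at most its value for $w=0$. By Lemma \ref{l-energy} with $K'$ and $\beta/8$, that value is at most $2\delta^{(1-\beta/2)K'}$. So $\mathbb E|\phi_j|^{2K'}\prec\delta^{(1-3\beta/4)K'}$. Insert this in \eqref{e-holder}.
\end{proof}

\subsection{All scales}
By conjugation it suffices to prove Theorem \ref{t-op} for $b=1$. Write $\Phi=\Phi_1$. Let $I\subset I_0$ and $J\subset J_0$ be intervals, and put $u=|I||J|$. For $j\in\Z/(2K+2)\Z$, let $\Delta_j=J$ if $j$ is even and $\Delta_j=I$ if $j$ is odd. On $\prod_j\Delta_j$ define
\[
\Psi(z)=\sum_j(-1)^j\Phi(z_j,z_{j+1}).
\]

\begin{proposition}\label{p-scales}
Fix $K\geq1$, $\beta\in(0,\frac1{10})$ and $\rho>0$. For $N\geq3$, let $Z$ be the set of $z\in\prod_j\Delta_j$ such that
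\[
\|\Psi(z)\|\leq\frac{\ln N}N\qquad\text{and}\qquad|z_{j+1}-z_{j-1}|\geq\rho|\Delta_{j+1}|\quad\text{for }j\neq0,K+1 .
\]
Then $Z$ has Lebesgue measure at most $(g\ln^2N)^KN^{-(1-\beta)K}$.
\end{proposition}

\begin{proof}
For $h\leq1$ a power of $2$, divide each $\Delta_j$ into $1/h$ equal parts, and call the products of these parts \emph{$h$-boxes}. We claim that if
\begin{equation}\label{e-range}
\frac{\ln N}{Nu\delta}\leq h\leq\frac\delta{\ln N},
\end{equation}
then in any $h$-box, the proportion of $\delta h$-boxes meeting $Z$ is at most $\delta^{(1-\beta)K}$.

Take an $h$-box meeting $Z$, and write its points as $z_j=z_j^0+h|\Delta_j|\zeta_j$ with $\zeta_j\in[0,1]$. Note that $hu\geq1/N$. By \eqref{e-int}, the mixed second differences of $\Phi$ on the box are $O(h^2u\ln N)$. Hence
\begin{equation}\label{e-add}
\Psi(z)=\Psi(z^0)+\sum_j(-1)^j\Theta\big((k_{z_j}-k_{z_j^0})G_j\big)+O(h^2u\ln N),\qquad G_j=k_{z_{j+1}^0}-k_{z_{j-1}^0}.
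\end{equation}
Put $h_j=h|\Delta_j|$ and $b_j(w)=z_j^0+h_jw$. Then
\[
k_{z_j}-k_{z_j^0}=\zeta_j\big(k_{z_j^0+h_j}-k_{z_j^0}\big)+h_j\,b_{j*}\psi_{\zeta_j}.
\]
We have $\|b_{j*}\psi_{\zeta_j}\|_1\prec1$, and $b_{j*}\psi_{\zeta_j}(w)\prec h_j|w-z_j^0|^{-3}$ for $|w-z_j^0|\geq2h_j$. Also $G_j(w)-G_j(z_j^0)\prec|\Delta_{j+1}||w-z_j^0|$ for $|w-z_j^0|\leq\frac12$. Integrating separately over this half-disc and its complement gives
\[
h_j\big\|(G_j-G_j(z_j^0))\,b_{j*}\psi_{\zeta_j}\big\|_1\prec h_j|\Delta_{j+1}|\kappa(h_j)+h_j^2\kappa(|\Delta_{j+1}|)\prec h^2u\ln N .
\]
Divide \eqref{e-add} by $hu$ and use \eqref{e-range}. We obtain vectors $v,v_j\in\sQ$, depending only on the box, such that
\begin{equation}\label{e-local}
\frac{\Psi(z)}{hu}=v+\sum_j\zeta_jv_j+\sum_jc_j\Theta b_{j*}\psi_{\zeta_j}+O(\delta),\qquad c_j=(-1)^j\frac{G_j(z_j^0)}{|\Delta_{j+1}|}.
\end{equation}
Here $|c_j|\leq1$. Since the box meets $Z$, we also have $|c_j|\geq\rho/18$ for $j\neq0,K+1$.

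Let $W=-v+\operatorname{span}\{v_j\}$, which has dimension $\leq2K+2$. On $Z$, the left side of \eqref{e-local} has norm $\leq\delta$. So $\sum c_j\Theta b_{j*}\psi_{\zeta_j}$ is within $O(\delta)$ of $W$ there. By \eqref{e-int}, this sum varies by $O(\kappa(\delta))$ on a $\delta h$-box. It is therefore within $\delta_1$ of $W$ on the whole of any $\delta h$-box meeting $Z$. Fix $\zeta_0$ and $\zeta_{K+1}$, and apply Lemma \ref{l-ball} to the other $2K$ variables. This proves the claim.

Now apply the claim with $h=h_*,h_*\delta,h_*\delta^2,\dots$, where $h_*$ is the largest power of $2$ not exceeding $\delta/\ln N$. Let $n\geq0$ be the number of these values which satisfy \eqref{e-range}. Then $\delta^n\leq2\ln^2N/(Nu\delta^2)\leq g\ln^2N/(Nu)$. The measure of $Z$ is at most $u^{K+1}\delta^{n(1-\beta)K}$, and the bound follows.
\end{proof}

\subsection{The operator norm}
It remains to arrange the separation required in Proposition \ref{p-scales}.

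\begin{proof}[Proof of Theorem \ref{t-op}]
Write $U=U_{1,N}$. Let $K\geq n$ be large in terms of $\beta$, and let $\rho$ be a power of $2$ which is small in terms of $K$ and $\beta$.

For a given $\xi$, choose dyadic subintervals $I\subset I_0$ and $J\subset J_0$ which maximize $u^{-\beta}\|\mathbf 1_IU\mathbf 1_J\|$, where $u=|I||J|$. The maximum exists because $\|\mathbf 1_IU\mathbf 1_J\|\leq u^{1/2}$. If $u<1/N$, this inequality gives $\|U\|\leq N^{-\frac12+\beta}$. Assume now that $u\geq1/N$. Put $V=\mathbf 1_IU\mathbf 1_J$ and $\lambda=\|V\|$, so that $\|U\|\leq N^\beta\lambda$. Choose unit vectors $f,f'$ with $Vf=\lambda f'$ and $V^*f'=\lambda f$.

Cut $J$ into consecutive equal intervals $J^1,\dots,J^{1/\rho}$. By maximality, $\|V\mathbf 1_{J^i}\|\leq\rho^\beta\lambda$. Colour the integers independently and uniformly with colours $1$ and $2$. For $k=1,2$, let $J_k$ be the union of those $J^i$ for which $i$ and $i+1$ both have colour $k$. Then $\dist(J_1,J_2)\geq\rho|J|$. The vector $V\mathbf 1_{J_k}f$ has mean $\frac\lambda4f'$. Its variance is at most
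\[
3\sum_i\|V\mathbf 1_{J^i}f\|^2\leq3\rho^{2\beta}\lambda^2 .
\]
The same construction applies to $I$ and $V^*$. So for suitable colourings,
\begin{equation}\label{e-sep}
\|V\mathbf 1_{J_k}f-\tfrac\lambda4f'\|\leq3\rho^\beta\lambda,\qquad
\|V^*\mathbf 1_{I_k}f'-\tfrac\lambda4f\|\leq3\rho^\beta\lambda\qquad(k=1,2).
\end{equation}

Let $E_0,E_1,E_2,\dots$ be the periodic sequence $J_1,I_1,J_2,I_2,J_1,\dots$. Let $V_j=V$ for even $j$ and $V_j=V^*$ for odd $j$. Put
\[
Y=\mathbf 1_{E_{K+1}}V_K\mathbf 1_{E_K}\cdots V_1\mathbf 1_{E_1}V_0\mathbf 1_{E_0}.
\]
Applying \eqref{e-sep} $K+2$ times gives $\|V_{K+1}Yf\|\geq\big(4^{-K-2}-3(K+2)\rho^\beta\big)\lambda^{K+2}$. By the choice of $\rho$, it follows that $\lambda^{2K+2}\prec\tr(Y^*Y)$.

The intervals and sets just chosen depend on $\xi$, but they range over a fixed list of $O(N^2)$ possibilities. For each fixed possibility,
\[
\mathbb E\tr(Y^*Y)=\int e^{-N^2\|\Psi(z)\|^2/2}\,dz,
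\]
where $z_j$ and $z_{-j}$ range over $E_j$ for $0\leq j\leq K+1$. On this domain the separation condition of Proposition \ref{p-scales} holds. Outside $Z$ the integrand is at most $e^{-\frac12\ln^2N}\prec N^{-K}$. Summing over the list, we get
\[
\mathbb E\|U\|^{2K+2}\prec N^{(2K+2)(\beta-\frac12)}+N^{2+(2K+2)\beta}(g\ln^2N)^KN^{-(1-\beta)K}.
\]
Take $(2K+2)$-th roots. For $K$ large, the result is $O(g^{1/2}N^{-\frac12+2\beta})$. Since $g$ is large, this is at most $gN^{-\frac12+2\beta}$.
\end{proof}

\end{document}
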